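\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\sk}{\par\smallskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\DD}{{\mathbf D}}
\newcommand{\RG}{{\mathbf R}\Gamma}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\alt}{\widetilde{\alpha}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\pr}{{\rm pr}}
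\newcommand{\ddd}{{\rm d}}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}
\newcommand{\tw}[1]{\langle #1\rangle}
\begin{document}
\title[Effective gaps for minimal exponents]{Effective gaps for minimal exponents and higher Du Bois singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\al$ be a rational number with denominator $q$, and put $B=(12nq)^{2(n+1)!}$. We show that no hypersurface singularity in $n$ variables has minimal exponent in $[\al-n/B,\al)$. Hence the higher Du Bois property of a hypersurface, or of a local complete intersection, is decided by a jet of the equations whose order is an explicit function of the ambient dimension. The bound is doubly exponential, as any such bound must be. It comes from a theorem approximating every minimal exponent from below by rational numbers with controlled denominators. The proof follows the low part of the Hodge filtration through a sequence of rescalings, using nearby cycles over a two-dimensional base.
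\end{abstract}
\maketitle

\centerline{\bf Introduction}
\bsn
Let $Y$ be a smooth complex algebraic variety of dimension $n$, and $X\subset Y$ a hypersurface defined by $f$ near a point $x$. The {\it minimal exponent} $\alt_x(f)$ is the negative of the largest root of $b_{f,x}(s)/(s{+}1)$, where $b_{f,x}(s)$ is the local Bernstein-Sato polynomial. It is a positive rational number at a singular point, and $+\infty$ at a smooth point. The log canonical threshold equals $\min(\alt_x(f),1)$.
\sk
Recall that $X$ is {\it $p$-Du Bois} if the K\"ahler forms $\Omega_X^i$ agree with the shifted graded pieces $\underline{\Omega}_X^i$ of the Du Bois complex for $i\les p$. By Jung, Kim, Saito and Yoon \cite{JKSY} and Musta\c t\u a, Olano, Popa and Witaszek \cite{MOPW},
$$X\ \hbox{is $p$-Du Bois at}\ x\iff\alt_x(f)\ges p+1.\leqno(1)$$
The minimal exponent is moreover $\mm_x$-adically continuous \cite[Prop.\,6.6]{MP}:
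$$|\alt_x(f)-\alt_x(g)|\les n/d\quad\hbox{if}\ \ f,g\in\mm_x^2\setminus\{0\},\ \ f-g\in\mm_x^d.\leqno(2)$$
This does not show that the closed condition in (1) survives a perturbation of high order. One has to know how closely a minimal exponent can approach $p+1$ from below.
\sk
Let $\T_n\subset\Q_{>0}$ be the set of minimal exponents of hypersurface singularities in smooth $n$-dimensional varieties. Musta\c t\u a and Popa \cite[\S6]{MP} asked whether $\T_n$ satisfies the ascending chain condition. For $\T_n\cap(0,1]$, that is, for log canonical thresholds, this is a theorem of de Fernex, Ein and Musta\c t\u a \cite{dFEM}. It builds on \cite{dFM}, \cite{Ko}, and was extended to singular ambient spaces in \cite{HMX}. These proofs argue by contradiction and do not estimate the gaps. We give an explicit estimate for the whole set $\T_n$. Put
$$B(n,q):=(12nq)^{2(n+1)!}.\leqno(3)$$
\msn
{\bf Theorem 1.} {\it For any positive rational number $\al$ with denominator $q$, we have}
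$$\T_n\cap\bigl[\al-n/B(n,q),\,\al\bigr)=\emptyset.$$
\ms
No condition is imposed on the singular locus or on the degree of the equation. Together with (1--2) this gives a uniform finite determinacy theorem.
\msn
{\bf Theorem 2.} {\it Let $x$ be a point of a smooth variety $Y$ of dimension $n$.
\sk\noindent
{\rm (i)} Let $\al,q$ be as above, and $f,g\in\mm_x\setminus\{0\}$ with $f-g\in\mm_x^{B(n,q)}$. Then $\alt_x(f)\ges\al$ if and only if $\alt_x(g)\ges\al$.
\sk\noindent
{\rm (ii)} Let $X,X'\subset Y$ be defined at $x$ by regular sequences $f_1,\dots,f_r$ and $g_1,\dots,g_r$ with $f_i-g_i\in\mm_x^{B(n+r-1,1)}$ for all $i$. Then, for every $p\ges0$, $X$ is $p$-Du Bois at $x$ if and only if $X'$ is.}
\ms
In \cite[Thm.\,1]{JKSY} the $p$-Du Bois property is also characterized by the triviality of the Hodge ideal $I_p(X)$. We can relax this condition by a fixed amount.
\msn
{\bf Corollary 1.} {\it A reduced hypersurface $X\subset Y$ is $p$-Du Bois if and only if $I_p((1-\varepsilon)X)=\OO_Y$ for $\varepsilon=n/B(n,1)$.}
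\ms
The bound (3) has size $q^{2^{O(n\log n)}}$ for $q\ges2$. Sylvester's sequence shows that doubly exponential growth in $n$ is unavoidable, see Remark 3.4a. We do not determine the optimal bound, and we do not expect the factor $\log n$ to be necessary.
\sk
Theorem 1 follows from a description of $\T_n$ at arbitrary scales. Take integers $M_1,\dots,M_n$ divisible by $6$, with $M_1\ges12$ and $M_{m+1}\ges2M_m$. Put
$$D_0:=1,\qquad D_m:=M_m^m\,(2+m\log_2M_m)\quad(1\les m\les n).\leqno(4)$$
\msn
{\bf Theorem 3.} {\it For each $a\in\T_n$ there are an integer $m\in[0,n]$ and a rational number $b$ with denominator at most $D_m$ such that
$$b\les a\les b+6(n-m)/M_{m+1}.\leqno(5)$$
For $m=n$ this means $a=b$.}
\ms
The denominator is controlled by $M_m$ and the error by $M_{m+1}$, which may be chosen as large as we like afterwards. In particular the question of Musta\c t\u a and Popa has a positive answer.
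\msn
{\bf Corollary 2.} {\it The set $\T_n$ satisfies the ascending chain condition, and its accumulation points are rational.}
\ms
Here is the idea of the proof of Theorem 3. We view $f/t-1$ as a function over a field of Puiseux series in $t$. The minimal exponent is detected by the low part of the Hodge filtration on the limit of its graph, twisted by a Kummer local system. This low part is already visible on some ball of radius $t^{1/M}$. On such a ball the function may be replaced by a polynomial of degree $M$, which bounds the denominators. If the low part has finite support there, it survives in the original singularity. Otherwise we use one coordinate as a parameter, and repeat with fewer variables and a smaller $M$. Each parameter adds an error $O(1/M)$.
\sk
Several ingredients are classical. Truncation on small balls is the method of Yomdin's quantitative Sard theorem \cite{Yo}. The choice of rapidly growing scales is familiar from the bounds for sums of unit fractions \cite{Cu}. Generic Kummer twists are used as in \cite{GL}, and Lemma 1.3 is a form of the Thom-Sebastiani theorem \cite{SS}. The passage to a smaller ball rests on Orgogozo's theorem \cite{Or}, which is the \'etale version of a theorem of Sabbah.
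\sk
Section 1 contains the facts on Hodge filtrations and Kummer twists that we need. Section 2 studies limits of graphs under rescaling. Section 3 proves the theorems and corollaries.
\msn
{\bf Convention.} Varieties are quasi-projective over $\C$, and points are closed points. All direct and inverse images are derived. We write $\Q_X$ for the constant object of $D^b{\rm MHM}(X)$.

\bsn\bsn
\centerline{\bf 1. Hodge levels and Kummer twists}
\bsn
This section collects three lemmas on the lowest step of the Hodge filtration, and recalls its relation with the spectrum.
\msn
{\bf 1.1. Hodge level.} We use mixed Hodge modules \cite{mhp}, \cite{mhm}, allowing coefficients in a cyclotomic field $k\subset\C$, which is enlarged when needed. The Hodge filtration is always taken on the direct factor where $k$ acts through the given embedding. Let $D(X)$ be the bounded derived category. For $H\in D(pt)$ set
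$$\lev H:=\min\{p\mid\Gr_F^pH^i(H)\ne0\ \hbox{for some}\ i\}\in\Z\cup\{+\infty\}.\leqno(1.1.1)$$
The stalk of $K\in D(X)$ at $x$ is denoted by $K_x$.
\msn
{\bf Lemma 1.1.} {\it If $\lev K_x>p$ for all $x\in X$, then $\lev\RG(X,K)>p$ and $\lev\RG_c(X,K)>p$.}
\msn
{\it Proof.} We may assume $p\in\Z$. Consider the objects $K$ such that $F_p$ vanishes on the right $\mathcal D$-modules underlying all the $H^i(\DD K)$. On a point this condition means $\lev K>p$. It is stable under cones by strictness. It is stable under proper direct images by the definition of the filtered direct image. It is also stable under $j_*$ and $j_!$ for the complement of a divisor, since the extended $F_p$ is generated by derivatives of sections of the $F_{p-i}$ ($i\ges0$) on the open set, see \cite[3.2.2--3]{mhp}, \cite[2.8]{mhm}. So it is stable under all direct images, with or without proper supports.
\sk
Now $K$ is a successive extension of objects $j_!V[i]$, where $j$ is the inclusion of a smooth stratum and $V$ is an admissible variation whose stalks have level $>p$. Such a $V$ satisfies the condition, and the lemma follows.
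\msn
{\bf 1.2. Kummer twists.} Let $z$ be the coordinate of $\A^1$. For $\ga\in\Q$ let $L_\ga$ be the variation of type $(0,0)$ on $\Gm$ with connection $\ddd+\ga\,\ddd z/z$. It depends only on $\ga$ mod $\Z$, and we extend it by zero to $\A^1$. For $H\in D(\A^1)$ with $\Q$-coefficients, put
$$H\tw{\ga}:=\RG_c(\Gm,H\otimes L_\ga).\leqno(1.2.1)$$
This vanishes if $\ga\notin\Z$ and the cohomology sheaves of $H$ are locally constant on $\A^1$.
\sk
We call $\ga$ {\it resonant} for $H$ if $\ga\in\Z$, or if $e^{2\pi i\ga}$ is an eigenvalue of the local monodromy at $0$ or $\infty$ of a cohomology sheaf of $H$. For non-resonant $\ga$ the two extensions of $H\otimes L_\ga$ from $\Gm$ to $\PP^1$ agree, so that
$$H\tw{\ga}\cong\RG(\Gm,H\otimes L_\ga).\leqno(1.2.2)$$
\msn
{\bf Lemma 1.2.} {\it The number $\lev H\tw{\ga}$ is constant on any interval containing no resonant number.}
\msn
{\it Proof.} If $H$ is a mixed Hodge module, then $H\tw{\ga}$ is concentrated in degree $0$ by (1.2.2) and Artin's vanishing theorem. So the perverse spectral sequence degenerates, and we may assume that $H$ is a mixed Hodge module on $\Gm$.
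\sk
The right-hand side of (1.2.2) is computed by the filtered de Rham complex on $\Gm$, extended at $0$ and $\infty$ by the logarithmic complex of the Deligne extension with residues in $[0,1)$, see \cite[3.11]{mhm}. The filtered $\OO$-module underlying $H\otimes L_\ga$ is that of $H$, and its Deligne extension is independent of $\ga$ in the interval. The term $\ga\,\ddd z/z$ of the differential vanishes on $\Gr_F$. So the graded complex is independent of $\ga$, and we conclude by strictness.
\msn
{\bf 1.3. Convolution.} Fix $N\ges2$, and put $g(\eta)=\eta_1^N+\cdots+\eta_j^N$. For $H$ as above define
$$H^{(j)}:=\pr_!\,(z-g(\eta))^*H\in D(\A^1),\leqno(1.3.1)$$
where $\pr:\A^j\times\A^1\to\A^1$ is the projection to the $z$-line.
\msn
{\bf Lemma 1.3.} {\it Let $\be\in\Q$ with $N\be\notin\Z$, and $\be'=\be+j/N$. If $\lev H\tw{\be}\les\be$, then $\lev H^{(j)}\tw{\be'}\les\be'$.}
\msn
{\it Proof.} By induction we may assume $j=1$. Setting $u=z-\eta^N$, we get
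$$H^{(1)}\tw{\be'}=\RG_c(\A^1,H\otimes K),$$
where $K$ is the direct image with proper supports of $(u+\eta^N)^*L_{\be'}$ on the $u$-line. The direct image of the constant sheaf by $v=\eta^N$ has $L_{-1/N}$ as a direct factor. So $K$ has a direct factor $K'$, which is the direct image of $v^*L_{-1/N}\otimes(u+v)^*L_{\be'}$. Its stalk at $u=0$ is $\RG_c(\Gm,L_\be)=0$. For $u\ne0$ we substitute $v=uw$, and find
$$K'=L_\be\otimes J[-1],\qquad J=H^1_c\bigl(\A^1\setminus\{0,-1\},\,w^*L_{-1/N}\otimes(1+w)^*L_{\be'}\bigr).$$
The space $J$ is one-dimensional. The residues in $[0,1)$ at $0,-1,\infty$ are $1-1/N$, $\{\be'\}$ and $1-\{\be\}$. Their sum is $d=2-(\lfloor\be'\rfloor-\lfloor\be\rfloor)\in\{1,2\}$, and $\Gr_F^0J=H^1(\PP^1,\OO(-d))$. Hence $\lev J=\lfloor\be'\rfloor-\lfloor\be\rfloor$. Since $H\tw{\be}\otimes J[-1]$ is a direct factor of $H^{(1)}\tw{\be'}$, the lemma follows.
\msn
{\bf 1.4. Spectrum.} Let $G$ be a polynomial with $G(0)=0$, having at most an isolated critical point at $0$. For $\be\in\Q\setminus\Z$ put
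$$\Sigma(G,\be):=(j_*j^*G^*L_\be)_0,$$
where $j$ is the inclusion of $\{G\ne0\}$. Up to a shift this is the cone of the logarithm of the unipotent monodromy $H_\lambda\to H_\lambda(-1)$, where $H_\lambda$ is the corresponding eigenspace of the Milnor cohomology. So it has the same level as $H_\lambda$. The definition and the symmetry of the spectrum \cite{St} then give
$$\lev\Sigma(G,\be)=\min\{p\in\Z\mid p+\{\be\}\ \hbox{is a spectral number of}\ G\}.\leqno(1.4.1)$$
The spectral numbers are normalized to be positive, and the smallest one is $\alt_0(G)$, see \cite[Rem.\,3.4a]{JKSY}. For example, for $G=x^2+y^3$ the level is $0$ at $\be=5/6$ and $1$ at $\be=1/6$.
\sk
We will also use the Thom-Sebastiani formula \cite{SS} and the restriction inequality \cite[Thm.\,E]{MP}:
$$\alt_0\bigl(f(x)-s^e\bigr)=\alt_0(f)+1/e\quad(e\ges2),\qquad\alt_0(G|_{s=0})\les\alt_0(G).\leqno(1.4.2)$$

\bsn\bsn
\centerline{\bf 2. Limits of graphs}
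\bsn
Here we attach a complex of mixed Hodge modules to a degenerating function, and compare these complexes on balls of different radii.
\msn
{\bf 2.1. The limit complex.} Let $R=\bigcup_{e\ges1}\C[t^{\pm1/e}]$, and let $R_+\subset R$ be the span of the positive powers of $t$. From now on $\be$ denotes a positive rational number which is not an integer.
\sk
A {\it model} is a variety $\X$ with a regular function $s=t^{1/e}$. Write $\X_0=\{s=0\}$ and $\X^*=\X\setminus\X_0$. For a regular function $W$ on $\X^*$, with graph embedding $\iota:\X^*\to\X\times\A^1$, define
$$\N(\X,W):=(\iota_*\Q_{\X^*})|_{\X_0\times\A^1},\qquad\E_\be(\X,W):=\pr_!\bigl(\N(\X,W)\otimes L_\be\bigr),\leqno(2.1.1)$$
where $\pr$ is the projection to $\X_0$. The following properties are immediate.
\sk\noindent
(a) Any morphism of models induces base change morphisms for $\N$ and $\E_\be$, and these are isomorphisms for smooth morphisms. Both complexes commute with direct images by proper morphisms which are isomorphisms over $\X^*$.
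\sk\noindent
(b) If $h$ is regular on $\X$, then $\N(\X,W+h)$ is the image of $\N(\X,W)$ by the automorphism $(x,z)\mapsto(x,z+h(x))$. In particular it equals $\N(\X,W)$ if $h$ vanishes on $\X_0$.
\sk
Let $X$ be smooth and affine, and $W\in\OO(X)\otimes R$. Take $\X=X\times{\rm Spec}\,\C[t^{1/e}]$. The complex $\N$ for $e$ is a direct factor of the one for any multiple of $e$. The two coincide as soon as the monodromy of the nearby cycle complex $\psi_s\iota_*\Q_{\X^*}$ is unipotent. We write $\N(W)$ and $\E_\be(W)$ for the complexes obtained with $e$ sufficiently divisible, and $\N(W)_x\in D(\A^1)$ for the restriction to $\{x\}\times\A^1$. Then $\E_\be(W)_x=\N(W)_x\tw{\be}$.
\sk
We say that $W$ is {\it $\be$-singular} at $x$ if
$$\lev\E_\be(W)_x\les\be.\leqno(2.1.2)$$
These points form a constructible set $Z_\be(W)\subset X$.
\msn
{\bf 2.2. Families.} Let $T$ be smooth, affine and irreducible, and $W\in\OO(T\times X)\otimes R$. Denote by $W_\tau$ the restriction to $\{\tau\}\times X$.
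\msn
{\bf Lemma 2.2.} {\it For $\tau$ in a dense open subset of $T$, the restriction of $\N(W)$ over $\tau$ is $\N(W_\tau)$. Moreover the set $\{(\tau,x)\mid x\in Z_\be(W_\tau)\}$ is constructible.}
\msn
{\it Proof.} A general fiber over $T$ is transversal to a given Whitney stratification. So restriction to it commutes with $\iota_*$ and with $\psi_s$, and the same $e$ can be used for $W$ and $W_\tau$. This proves the first assertion. The second follows by noetherian induction on $T$.
\msn
{\bf 2.3. Denominators of resonant numbers.} Let $x=(x_1,\dots,x_m)$ with $m\ges1$.
\msn
{\bf Lemma 2.3.} {\it Assume $W\in R[x]$ is congruent modulo $R_+[x]$ to a polynomial of degree at most $M$ in $x$, where $M\ges2$. Then, for any $y\in\A^m$, the resonant numbers of $\N(W)_y$ have denominators at most $M^m(2+m\log_2M)$.}
\msn
{\it Proof.} By 2.1\,(b) we may assume $\deg W\les M$. The complex $\N(W)$ is the shifted cone of an endomorphism of the constructible complex $\psi_s\iota_*\Q_{\X^*}$. So it suffices to consider the monodromy eigenvalues of the latter on $\{y\}\times\A^1$. For general $z$, its stalk at $(y,z)$ is the cohomology of the Milnor fiber at $(y,0)$ of the function $s$ on the closure of $\{W=z,\ s\ne0\}$. This closure is smooth outside $s=0$.
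\sk
We use L\^e's attaching theorem, see \cite{Le}, \cite{Ma}. It says that a smooth Milnor fiber of dimension $k$ is obtained, up to homotopy, from its section by a general hyperplane $\ell=0$ by attaching one $k$-cell for each critical point of $\ell$ on it. We apply this to the successive general hyperplane sections. The $k$-dimensional one is an open subset of a hypersurface of degree at most $M$ in $\C^{k+1}$. By B\'ezout's theorem there are at most $M(M-1)^k$ cells of dimension $k$. So all the Betti numbers are at most $M^m$.
\sk
The cohomology sheaves are defined over $\Q$. Hence an eigenvalue of order $d$ satisfies $\varphi(d)\les M^m$, where $\varphi$ is Euler's function. If $d$ has $w$ distinct prime factors, then $d/\varphi(d)\les w+1$ and $2^{w-1}\les\varphi(d)$. This gives the bound.
\msn
{\bf 2.4. Passing to a larger ball.} For $c\in R_+^m$ and $\rho\in\Q_{>0}$, we regard $W(c+t^\rho\xi)\in R[\xi]$ as the restriction of $W$ to the ball with center $c$ and radius $t^\rho$.
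\msn
{\bf Lemma 2.4.} {\it If $Z:=Z_\be\bigl(W(c+t^\rho\xi)\bigr)$ is finite and non-empty, then $W$ is $\be$-singular at $0$.}
\msn
{\it Proof.} Let $\X$ be the blow-up of $\A^m\times{\rm Spec}\,\C[s]$ along the ideal $(t^\rho,x-c)$. Its fiber over the origin is $\PP^m$, and contains the affine space with coordinates $\xi$. Let $K$ be the restriction of $\E_\be(\X,W)$ to this fiber. By 2.1\,(a) we have $\E_\be(W)_0=\RG(\PP^m,K)$. Consider the composition
$$\RG_c(\A^m,K)\to\RG(\PP^m,K)\to\textstyle\bigoplus_{\xi\in Z}K_\xi.$$
Its cone is $\RG_c(\A^m\setminus Z,K)[1]$, which has level $>\be$ by Lemma 1.1. So the composition is bijective on $\Gr_F^p$ of the cohomology for $p\les\be$. The last term has level $\les\be$, hence so does the middle one.
\msn
{\bf 2.5. Passing to a smaller ball.} In the opposite direction no finiteness is needed.
\msn
{\bf Proposition 2.5.} {\it If $W\in R[x]$ is $\be$-singular at $0$ and $\rho\in\Q_{>0}$, there is $c\in R_+^m$ such that $W(c+t^\rho x)$ is $\be$-singular at $0$.}
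\msn
{\it Proof.} The function $W(u+t^\rho x_1,x_2,\dots,x_m)$ of $(u,x)$ is a smooth pull-back of $W$, so it is $\be$-singular at the origin. Treating the variables one at a time, we are reduced to the following assertion:
$$\begin{array}{l}\hbox{If $V\in R[u,x]$ is $\be$-singular at $(0,0)$,}\\ \hbox{then $V(c,x)$ is $\be$-singular at $0$ for some $c\in R_+$.}\end{array}\leqno(2.5.1)$$
Fix a sufficiently divisible $e$, and let $S={\rm Spec}\,\C[u,s]$. For a variety $S'$ over $S$, let $K(S')\in D(S'_0)$ be the restriction of $\E_\be(S'\times\A^m,V)$ to $S'_0\times\{0\}$. We claim that there is a proper birational morphism $S'\to S$, with $S'$ smooth and $S'_0$ a divisor with simple normal crossings, such that the following hold for $S'$ and for its blow-up at any node of $S'_0$.
\sk\noindent
(i) If $b$ is a smooth point of the reduced curve $S'_0$, there is a smooth curve $\Delta$ through $b$, transversal to $S'_0$, such that $K(S')_b\to K(\Delta)_b$ is an isomorphism.
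\sk\noindent
(ii) Let $b$ be a node, $S''$ the blow-up at $b$, and $E^\circ$ the exceptional curve minus its two nodes. Then $K(S')_b\to\RG(E^\circ,K(S''))$ is an isomorphism.
\sk
The morphisms are given by 2.1\,(a), so the claim can be checked on the underlying constructible complexes. Let $\G$ be the extension by zero to $S\times\A^m\times\PP^1$ of the local system $L_\be$ on the part of the graph of $V$ where $sz\ne0$. Consider the triples $(Y_i,y_i,\G_i)$, $i=1,2,3$, given by
$$(\A^m,0,\pr_*\G),\qquad(\A^m\times\PP^1,(0,0),\G),\qquad(\A^m\times\PP^1,(0,\infty),\G).$$
Pull $\G_i$ back to $S'\times Y_i$, and let $K_i(S')$ be the restriction of $j_*j^*\G_i$ to $S'_0\times\{y_i\}$, where $j$ is the inclusion of $\{s\ne0\}$. The decomposition $\PP^1=\Gm\sqcup\{0,\infty\}$ gives a distinguished triangle
$$K(S')\to K_1(S')\to K_2(S')\oplus K_3(S')\buildrel{+1}\over\to,$$
compatible with the base change morphisms. So it suffices to treat the $K_i$. The $\G_i$ are defined over the ring of integers of $k$. By Nakayama's lemma and the comparison theorem, we may reduce them modulo a maximal ideal and use \'etale cohomology.
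\sk
Orgogozo's theorem \cite[Thm.\,1.1 and 6.1]{Or} says that, after a modification $S'\to S$, the nearby cycles of $\G_i$ over the base $S'$ are constructible and commute with any base change. In terms of stalks this means the following, see also \cite[\S1]{Il}. There is a curve $C\subset S'$ such that, for each $b\in S'_0$, the direct image $\V$ of $\G_i$ by the morphism of strict henselizations
$$(S'\times Y_i)_{(b,y_i)}\to S'_{(b)}$$
is constructible, has locally constant cohomology sheaves outside $C$, and commutes with any base change on $S'$. These properties persist under further modifications. So we may assume that they hold for $i=1,2,3$, that $S'$ is smooth, and that $C$ is a divisor with simple normal crossings containing $S'_0$. For any $S''\to S'$ and any point $b''$ over $b$, we then have
$$K_i(S'')_{b''}=\RG\bigl(S''_{(b'')}\setminus\{s=0\},\V\bigr).\leqno(2.5.2)$$
\sk
In case (i), let $\Delta$ be the other branch of $C$ at $b$ if there is one, and any transversal curve otherwise. The complex $\V$ is constructible for the stratification by the two coordinate axes $S'_0$ and $\Delta$. So its cohomology on the complement of $S'_0$ is that on $\Delta\setminus\{b\}$, and (i) follows from (2.5.2).
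\sk
In case (ii), $\V$ is locally constant on the complement of the two axes. By (2.5.2), $K_i(S'')|_{E^\circ}$ is the restriction of $j_*j^*\V$ formed on the blow-up. Both sides of (ii) therefore compute the cohomology of the local fundamental group $\widehat\Z^2$ with coefficients in $\V$. The claim is proved.
\sk
By hypothesis $\lev K(S)_0\les\be$. This complex is the cohomology of $K(S')$ on the fiber over the origin. By Lemma 1.1 there is a point $b$ of that fiber with $\lev K(S')_b\les\be$. If $b$ is a node, then (ii) and Lemma 1.1 allow us to replace it by a point of $E^\circ$. So (i) gives a curve $\Delta$ with $\lev K(\Delta)_b\les\be$.
\sk
\'Etale locally on $\Delta$, some root $s'$ of $s$ is a coordinate at $b$. Let $c\in R_+$ be a Taylor polynomial of $u|_\Delta$ in $s'$ of sufficiently high order. Then $V(u,x)-V(c,x)$ is regular and divisible by $s'$. By 2.1\,(b), $V(c,x)$ is $\be$-singular at $0$. This proves (2.5.1).
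\msn
{\bf 2.6. Relation with the minimal exponent.} Let $f\in\C[x_1,\dots,x_n]$ vanish at $0$ and have an isolated critical point there. Put $a=\alt_0(f)$.
\msn
{\bf Proposition 2.6.} {\it {\rm (i)} The function $f/t-1$ is $\be$-singular at $0$ for $\be=a+1/e$, if $e$ is sufficiently divisible.
\sk\noindent
{\rm (ii)} Let $F\in f+R_+[x]$. Assume that $W=F/t-1$ is $\be$-singular at $0$, and that $\be$ is not resonant for $\N(W)_0$. Then $a\les\be$.}
\msn
{\it Proof.} In (i) put $F=f$ and $W=f/t-1$. In both cases write $t=s^e$, with $e$ sufficiently divisible and $e\be\in\Z$. Put $G=F-t\in\C[x,s]$. In (ii) we may add a general multiple of $s^{e+1}$ to $F$ without changing $\N(W)$. By Bertini's theorem we may thus assume that $G$ has at most an isolated critical point at $0$.
\sk
On $U=\{sG\ne0\}$ we have $G^*L_\be\cong W^*L_\be$. Take the direct image of this local system by the graph embedding $({\rm id},W):U\to\A^{n+1}\times\PP^1$, and let $P$ be its restriction to $\{0\}\times\PP^1$. Then
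$$P|_{\Gm}=\N(W)_0\otimes L_\be.$$
By proper base change, $\RG(\PP^1,P)$ is the stalk at $0$ of the direct image from $U$ to $\A^{n+1}$. The Gysin triangle for the divisor $s=0$ therefore reads
$$\Sigma(G,\be)\to\RG(\PP^1,P)\to\Sigma(f,\be)(-1)[-1]\buildrel{+1}\over\to.\leqno(2.6.1)$$
\sk
In (ii), $\E_\be(W)_0$ is a direct factor of $\RG(\PP^1,P)$ by (1.2.2). So one of the outer terms of (2.6.1) has level $\les\be$. By (1.4.1), either $G$ or $f$ has a spectral number $\les\be$. Hence $a\les\be$ by (1.4.2).
\sk
In (i), $\be$ is the smallest spectral number of $G$ by (1.4.2). For large $e$ it is not congruent mod $\Z$ to any spectral number of $f$. So $\Sigma(f,\be)=0$ and $\lev\RG(\PP^1,P)\les\be$. It remains to show that $P_0=P_\infty=0$.
\sk
Near $z=0$, replacing $s$ by $s(1+z)^{1/e}$ turns the graph $f=s^e(1+z)$ into a product with the $z$-disc. Since $\be\notin\Z$, we get $P_0=0$. The stalk $P_\infty$ is computed on the sets $\{0<|s^e|<\delta|f(x)|\}$ in a small polydisc, with $\delta$ small. These are punctured disc bundles over $\{f\ne0\}$, on which $G^*L_\be\cong f^*L_\be$. So $P_\infty=0$, because $\Sigma(f,\be)=0$.

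\bsn\bsn
\centerline{\bf 3. Proofs of Theorems 1--3 and Corollaries 1--2}
\bsn
We prove Theorem 3 first. In 3.1--2, $f$ and $a$ are as in 2.6. We write $x=(x',x'')\in\A^j\times\A^m$ with $j+m=n$.
\msn
{\bf 3.1. An upper bound for the minimal exponent.} The next lemma shows that directions along which the limit complex is constant on a large ball contribute little to $a$.
\msn
{\bf Lemma 3.1.} {\it Let $c\in R_+^j$ and $r\in\Q_{>0}$, and let $N\ges2$ be an integer with $Nr<1$. Put
$$U(\eta,x'')=f(c+t^r\eta,x'')/t-1.$$
Assume that the restriction of $\N(U)$ to $\A^j\times\{0\}\times\A^1$ is the pull-back of some $H\in D(\A^1)$. Assume also that $\lev H\tw{\be}\les\be$ for all $\be$ in a non-empty interval $(b,b')$. Then $a\les b+j/N$.}
\msn
{\it Proof.} Let $g$ be as in 1.3, and put
$$F=f+t^{1-Nr}g(x'-c)\in f+R_+[x],\qquad W=F/t-1.$$
Blow up the ideal $(t^r,x'-c)$. The fiber over the origin is $\PP^j$. In the chart $x'=c+t^r\eta$ we have $W=U+g(\eta)$. By 2.1\,(b), the limit complex of $W$ on $\A^j\times\A^1\subset\PP^j\times\A^1$ is $K=(z-g(\eta))^*H$. So 2.1\,(a) gives a factorization of the natural morphism
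$$H^{(j)}=\pr_!K\to\N(W)_0\to\pr_*K.\leqno(3.1.1)$$
\sk
The cone of the composition has locally constant cohomology sheaves on $\A^1$. Indeed, consider the vector field
$$\partial_z+(N\eta_i^{N-1})^{-1}\partial_{\eta_i}$$
on the chart of $\PP^j\times\A^1$ where $1/\eta_i$ is a coordinate. It is regular, annihilates $z-g(\eta)$, and equals $\partial_z$ along the hyperplane at infinity. So the direct image of $K$ on $\PP^j\times\A^1$, restricted to that hyperplane, is locally constant in the direction of $z$.
\sk
It follows that $H^{(j)}\tw{\be'}$ is a direct factor of $\E_{\be'}(W)_0$ for any $\be'\notin\Z$. Choose $\be\in(b,b')$ with a large prime denominator, and put $\be'=\be+j/N$. Then $W$ is $\be'$-singular at $0$ by Lemma 1.3, and $\be'$ is not resonant by Lemma 2.3. Proposition 2.6\,(ii) gives $a\les\be+j/N$. Now let $\be$ tend to $b$.
\msn
{\bf 3.2. Descent on the number of variables.} Let $M_m$ and $D_m$ be as in (4), and put
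$$\rho_m=1/M_m\quad(1\les m\les n),\qquad\rho_{n+1}=0,\qquad\sigma_m=\textstyle\sum_{i>m}\rho_i.$$
By Proposition 2.6\,(i) we can fix $\be>a$ such that $f/t-1$ is $\be$-singular at $0$, and
$$(a,\be]\ \hbox{contains no rational number with denominator}\ \les D_n.\leqno(3.2.1)$$
\sk
An {\it $m$-frame} consists of an ordering of the coordinates, a smooth irreducible affine variety $T$ of dimension $j=n-m$, and an element $\Phi=(\Phi',\Phi'')\in(\OO(T)\otimes R_+)^n$, subject to two conditions.
\sk\noindent
(A) The form $\ddd\Phi_1\wedge\cdots\wedge\ddd\Phi_j$, with $\ddd$ taken along $T$, has order $\sigma_m$ in $t$.
\sk\noindent
(B) For all $\tau\in T$, the function $f\bigl(\Phi'(\tau),\Phi''(\tau)+t^{\rho_{m+1}}\xi\bigr)/t-1$ of $\xi\in\A^m$ is $\be$-singular at $0$.
\sk
There is an $n$-frame, with $T$ a point and $\Phi=0$. Let $m$ be minimal such that an $m$-frame exists. Let $b$ be the largest rational number $\les\be$ with denominator at most $D_m$. By (3.2.1),
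$$\lfloor\be\rfloor\les b\les a<\be.\leqno(3.2.2)$$
\msn
{\bf Proposition 3.2.} {\it There is an $m$-frame such that, for all $\tau\in T$ and all $\be'\in(b,\be)$, the function
$$U_\tau(x''):=f(\Phi'(\tau),x'')/t-1$$
is $\be'$-singular at $0$.}
\msn
{\it Proof.} If $m=0$, then $U_\tau\in R$, and $\N(U_\tau)$ is supported on at most one point. So only the integers are resonant, and the assertion follows from (B) and Lemma 1.2. We now assume $m\ges1$.
\sk
{\it Step 1: shrinking the radius.} Apply Proposition 2.5 with $\rho=\rho_m-\rho_{m+1}$. For each $\tau$ we get $c\in R_+^m$ such that
$$f\bigl(\Phi'(\tau),\,\Phi''(\tau)+t^{\rho_{m+1}}c+t^{\rho_m}\xi\bigr)/t-1$$
is $\be$-singular at $0$. The space $R_+^m$ is a countable union of finite-dimensional subspaces $P$. For each $P$, the pairs $(\tau,c)\in T\times P$ with this property form a constructible set by Lemma 2.2. As $\C$ is uncountable, one of these sets dominates $T$. It contains a smooth irreducible affine variety \'etale over $T$.
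\sk
Replace $T$ by this variety, and $\Phi''$ by $\Phi''+t^{\rho_{m+1}}c$. Condition (A) is preserved. So is (B), since translation by $c\in R_+^m$ is the identity on $s=0$. In addition, the function
$$V_\tau(\xi):=f\bigl(\Phi'(\tau),\Phi''(\tau)+t^{\rho_m}\xi\bigr)/t-1$$
is now $\be$-singular at $0$ for all $\tau$.
\sk
{\it Step 2: finiteness.} The set $Z=\{(\tau,\xi)\mid\xi\in Z_\be(V_\tau)\}$ is constructible. Suppose its general fiber over $T$ is infinite. After reordering the coordinates $x''$, the map $(\tau,\xi_1):Z\to T\times\A^1$ is dominant. Choose a smooth irreducible affine $T_1\subset Z$ which is \'etale over $T\times\A^1$.
\sk
Apply Lemma 2.2 to $V$ over $T$ and over $T\times\A^1$. After shrinking $T_1$, the function $V_\tau(\xi_1,\cdot\,)$ is $\be$-singular at $(\xi_2,\dots,\xi_m)$ for all $(\tau,\xi)\in T_1$. So $T_1$ and $(\Phi',\Phi''+t^{\rho_m}\xi)$ satisfy (B) for $m-1$. They also satisfy (A), since
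$$\ddd\Phi_1\wedge\cdots\wedge\ddd\Phi_j\wedge\ddd(\Phi_{j+1}+t^{\rho_m}\xi_1)=t^{\rho_m}\,\ddd\Phi_1\wedge\cdots\wedge\ddd\Phi_j\wedge\ddd\xi_1.$$
This contradicts the minimality of $m$. Shrinking $T$, we may thus assume that $Z_\be(V_\tau)$ is finite and non-empty for all $\tau$.
\sk
{\it Step 3: lowering $\be$.} The terms of $V_\tau$ of degree $d$ in $\xi$ have order at least $d/M_m-1$ in $t$. So Lemma 2.3 applies with $M=M_m$, and shows that no number in $(b,\be]$ is resonant at any point of $\A^m$. By Lemma 1.2 and (3.2.2), we get $Z_{\be'}(V_\tau)=Z_\be(V_\tau)$ for all $\be'\in(b,\be)$. Since $V_\tau(\xi)=U_\tau(\Phi''(\tau)+t^{\rho_m}\xi)$, the proposition follows from Lemma 2.4.
\msn
{\bf 3.3. Proof of Theorem 3.} The real numbers $a$ satisfying (5) for some $m$ and $b$ form a closed set. Given any singular germ, take its Taylor polynomial of degree $d-1$ in \'etale coordinates, and add a general form of degree $d$. The result has an isolated singularity, and its minimal exponent tends to the given one as $d\to\infty$ by (2). So we may assume that $f$ is as in 2.6.
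\sk
Take $m$, $b$ and the frame of Proposition 3.2. We know that $b\les a$. If $m=n$, then $U_\tau=f/t-1$. Proposition 2.6\,(ii), applied to non-resonant numbers $\be'$ tending to $b$, gives $a=b$.
\sk
Assume $m<n$, and put
$$\sigma=\sigma_m,\qquad r=5/M_{m+1},\qquad N=M_{m+1}/6.$$
Then $N\ges2$ and $Nr<1$. Also $r>2\sigma$, since $\sigma<2/M_{m+1}$. We will show that the limit complex is constant on a ball of radius $t^r$ around a general $\Phi'(\tau)$.
\sk
Shrinking $T$, we may assume that it has \'etale coordinates. By (A) we may also assume that the Jacobian matrix $J=\partial\Phi'/\partial\tau$ has determinant $t^\sigma v$, with $v$ a unit along $s=0$. Consider the following equation for $h\in\A^j$:
$$\Phi'(\tau+t^{r-\sigma}h)=\Phi'(\tau)+t^r\eta.\leqno(3.3.1)$$
Expand the left-hand side, and multiply by $t^{-r}J^{\rm adj}$, where $J^{\rm adj}$ is the adjugate matrix. The equation becomes
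$$v\,h+t^{r-2\sigma}Q(\tau,h,s)=J^{\rm adj}\eta,$$
with $Q$ regular. Since $r>2\sigma$, Hensel's lemma solves it on an \'etale neighborhood of $T\times\A^j\times\{s=0\}$. The resulting map
$$(\tau,\eta,s)\mapsto(\tau+t^{r-\sigma}h,\,s)$$
is the projection on $s=0$, and hence is smooth along $s=0$.
\sk
Regard the $U_\tau$ as one function $U$ on $T\times\A^m$, and put
$$\widetilde U(\tau,\eta,x'')=f(\Phi'(\tau)+t^r\eta,x'')/t-1.$$
By (3.3.1) and 2.1\,(a), $\N(\widetilde U)$ is the pull-back of $\N(U)$ by the projection forgetting $\eta$. By Lemma 2.2, $\N(\widetilde U_\tau)$ is then the pull-back of $\N(U_\tau)$ for general $\tau$. In view of Proposition 3.2, Lemma 3.1 applies with $c=\Phi'(\tau)$ and $H=\N(U_\tau)_0$. We obtain
$$a\les b+j/N=b+6(n-m)/M_{m+1},$$
and Theorem 3 is proved.
\msn
{\bf 3.4. Proofs of Theorems 1--2.} Put $u=12nq$, and define
$$M_1=u,\qquad M_{m+1}=u\,M_m^{m+1}\quad(1\les m\les n).$$
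Then $M_m=u^{e_m}$ with $e_m=m!\sum_{i=1}^m1/i!<2\,m!$. In particular $M_{n+1}<B(n,q)$. Since $M_m\ges12^m$, we have $2+m\log_2M_m\les M_m$. Therefore
$$D_m\les M_{m+1}/(12nq)\qquad(0\les m\les n).$$
Let $a\in\T_n$ with $a<\al$, and take $m,b$ as in Theorem 3. As $b<\al$, we have $\al-b\ges1/(qD_m)\ges12n/M_{m+1}$. By (5),
$$\al-a\ges6n/M_{m+1}>n/B(n,q).$$
This proves Theorem 1.
\sk
In Theorem 2\,(i), $f$ and $g$ are both smooth or both singular at $x$. In the singular case suppose $\alt_x(g)<\al$. Then $\alt_x(g)<\al-n/B(n,q)$ by Theorem 1, and so $\alt_x(f)<\al$ by (2). The converse follows by symmetry.
\sk
For (ii), consider the hypersurface $\sum_iy_if_i=0$ in $Y\times\PP^{r-1}$. By \cite[Thm.\,1.1 and 1.3]{CDMO} and \cite[Thm.\,F]{MP2}, $X$ is $p$-Du Bois at $x$ if and only if this hypersurface has minimal exponent at least $p+r$ at every point of $\{x\}\times\PP^{r-1}$. The same holds for $X'$ and $\sum_iy_ig_i$. At each such point the two local equations differ by a function of order at least $B(n+r-1,1)$. So (ii) follows from (i) with $\al=p+r$.
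\msn
{\bf Remark 3.4a.} Let $s_1=2$ and $s_{k+1}=s_k^2-s_k+1$, so that $s_k>2^{2^{k-2}}$. For $n=k+2p$, the polynomial
$$x_1^{s_1}+\cdots+x_k^{s_k}+y_1^2+\cdots+y_{2p}^2$$
has minimal exponent $p+1-1/(s_{k+1}-1)$. For $k\ges2$, adding $x_k^{s_k-1}$ raises the minimal exponent to $p+1$. So the bounds in Theorems 1--2 must grow doubly exponentially in $n$, even for $q=1$.
\msn
{\bf Remark 3.4b.} Theorem 2\,(i) has no analogue for the strict inequality $\alt_x(f)>\al$. Indeed, $y_1^2+\cdots+y_{2p+2}^2+w^d$ has minimal exponent $p+1+1/d$, and this drops to $p+1$ when the last term is removed, however large $d$ is.
\msn
{\bf 3.5. Proofs of Corollaries 1--2.} By \cite[Cor.\,C]{MP}, the ideal $I_p((1-\varepsilon)X)$ is trivial if and only if the minimal exponent is at least $p+1-\varepsilon$ at every point. So Corollary 1 follows from Theorem 1 and (1).
\sk
For Corollary 2, let $\al$ be any real number. Let $\delta_m>0$ be the distance from $\al$ to the set of rational numbers different from $\al$ with denominator at most $D_m$. Choose the $M_{m+1}$ successively so that $6n/M_{m+1}<\delta_m/2$. Let $a\in\T_n$ with $|a-\al|<\delta_n/2$, and take $m,b$ as in Theorem 3. Then $|b-\al|<\delta_m$, and hence $b=\al$. Thus $\al$ is rational and $a\ges\al$. Both assertions follow.

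\begin{thebibliography}{MOPW}
\bibitem[CDMO]{CDMO} Q. Chen, B. Dirks, M. Musta\c t\u a, S. Olano, $V$-filtrations and minimal exponents for local complete intersections, J. Reine Angew. Math. 811 (2024).
\bibitem[Cu]{Cu} D. R. Curtiss, On Kellogg's Diophantine problem, Amer. Math. Monthly 29 (1922).
\bibitem[dFEM]{dFEM} T. de Fernex, L. Ein, M. Musta\c t\u a, Shokurov's ACC conjecture for log canonical thresholds on smooth varieties, Duke Math. J. 152 (2010).
\bibitem[dFM]{dFM} T. de Fernex, M. Musta\c t\u a, Limits of log canonical thresholds, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[GL]{GL} O. Gabber, F. Loeser, Faisceaux pervers $\ell$-adiques sur un tore, Duke Math. J. 83 (1996).
\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, ACC for log canonical thresholds, Ann. of Math. 180 (2014).
\bibitem[Il]{Il} L. Illusie, Around the Thom-Sebastiani theorem, Manuscripta Math. 152 (2017), arXiv:1604.07004.
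\bibitem[JKSY]{JKSY} S.-J. Jung, I.-K. Kim, M. Saito, Y. Yoon, Higher Du Bois singularities of hypersurfaces, Proc. London Math. Soc. 125 (2022), arXiv:2107.06619.
\bibitem[Ko]{Ko} J. Koll\'ar, Which powers of holomorphic functions are integrable?, arXiv:0805.0756.
\bibitem[Le]{Le} L\^e D\~ung Tr\'ang, Some remarks on relative monodromy, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.
\bibitem[Ma]{Ma} D. Massey, Hypercohomology of Milnor fibres, Topology 35 (1996).
\bibitem[MOPW]{MOPW} M. Musta\c t\u a, S. Olano, M. Popa, J. Witaszek, The Du Bois complex of a hypersurface and the minimal exponent, Duke Math. J. 172 (2023).
\bibitem[MP1]{MP} M. Musta\c t\u a, M. Popa, Hodge ideals for $\Q$-divisors, $V$-filtration, and minimal exponent, Forum Math. Sigma 8 (2020), arXiv:1807.01935.
\bibitem[MP2]{MP2} M. Musta\c t\u a, M. Popa, Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension, Forum Math. Pi 10 (2022).
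\bibitem[Or]{Or} F. Orgogozo, Modifications et cycles proches sur une base g\'en\'erale, Int. Math. Res. Not. (2006). Theorem numbers refer to arXiv:math/0507475.
\bibitem[Sa1]{mhp} M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).
\bibitem[Sa2]{mhm} M. Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).
\bibitem[SS]{SS} J. Scherk, J. H. M. Steenbrink, On the mixed Hodge structure on the cohomology of the Milnor fibre, Math. Ann. 271 (1985).
\bibitem[St]{St} J. H. M. Steenbrink, Mixed Hodge structure on the vanishing cohomology, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.
\bibitem[Yo]{Yo} Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, Math. Ann. 264 (1983).
\end{thebibliography}
\end{document}
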